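\documentclass[12pt]{amsart}

\title{Counting Wildly Ramified Local Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\newcommand\A{\mathbb A}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\Ql{\overline{\mathbb Q}_\ell}
\newcommand\cO{\mathcal O}
\newcommand\Frob{\mathrm{Frob}}
\DeclareMathOperator\cond{cond}
\DeclareMathOperator\diag{diag}
\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\ord{ord}
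\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Sw{Sw}
\DeclareMathOperator\tr{tr}

\begin{document}

\begin{abstract}
Following Deligne, one expects a curve over $\F_q$ to carry about $q^{d/2}$
Frobenius-fixed irreducible $\ell$-adic local systems with given local monodromy,
where $d$ is determined by the Artin conductor of the adjoint representation.
We prove that $q^{d/2}$ is an asymptotic upper bound
for every curve, every rank, and arbitrarily wild monodromy.
We then show that it is the true asymptotic
whenever the genus is at least two or $d$ is large compared with the rank.
In these cases, all local monodromy permitted by class field theory
is realized by an irreducible local system.
\end{abstract}

\maketitle

Let $X$ be a smooth, projective, geometrically connected curve of genus~$g$
over a finite field~$\F_q$, let $S$ be a finite set of closed points,
and let $X^\circ=X\setminus S$.
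A bar denotes base change to an algebraic closure of~$\F_q$.
Over the complex numbers, the local systems on a punctured curve
with given local monodromy are parameterized by a variety.
The $\ell$-adic local systems on $\overline X{}^\circ$ have no such moduli space,
but Frobenius permutes them and one can count its fixed points.

In 1981, Drinfeld \cite{drinfeld81} carried out this count
in rank two with $S$ empty.
For the $m$th power of Frobenius his answer
is a combination of $m$th powers of Weil numbers,
of which the largest is $q^{4g-3}$ when $g\geq2$.
The exponent is half the dimension of the complex variety.
Deligne \cite{deligne15} later proposed that this is a general phenomenon.

To describe the general problem, fix $n\geq2$
and choose for each $s\in\overline S$ an $n$-dimensional $\ell$-adic
representation~$R_s$ of the inertia group at~$s$,
in such a way that the family $R=(R_s)$ is stable under Frobenius.
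Let $E(R)$ be the set of isomorphism classes of irreducible local systems
on $\overline X{}^\circ$ with local monodromy~$R$,
and let $N_m(R)$ be the number of elements of $E(R)$ fixed by~$\Frob^m$.
The role of the dimension is played by
\[
d=d(R)=(2g-2)n^2+2+\sum_{s\in\overline S}\cond\End R_s,
\]
where $\cond$ is the Artin conductor.
Deligne's conjectures have mostly been studied for tame~$R$,
but the prediction for the dominant term makes sense for any ramification.

\begin{conjecture}
\label{conj}
If $N_m(R)\neq0$ for some $m$,
then $N_m(R)\sim q^{md/2}$ as $m\to\infty$.
\end{conjecture}

Beyond Drinfeld's case, $N_m(R)$ has been computed
by Deligne and Flicker \cite{deligne_flicker13}
for principal unipotent monodromy at two or more places;
by Flicker \cite{flicker15} in rank two with one such place;
by Arinkin \cite[Th\'eor\`eme~3.5]{deligne15}
for split semisimple monodromy in general position;
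and by Yu for $S$ empty in all ranks \cite{yu23},
for generic regular semisimple monodromy \cite{yu_generic},
and for all tame monodromy in rank two and odd characteristic \cite{yu_rank2}.
All of these cases are tame.
For wild monodromy the results are more scattered.
Katz \cite[Theorem~5.0.2]{katz96} showed on the projective line
that $E(R)$ has at most one element when $d=0$;
Gross \cite{gross11} computed automorphic multiplicities
with Steinberg and simple supercuspidal components;
and Fouvry, Kowalski, and Michel \cite{fkm13}
bounded the number of sheaves of bounded conductor on the line
by a large power of~$q$.
Yu \cite[Section~1.1]{yu_rank2} conjectures a formula
for simple supercuspidal monodromy in rank two,
and reports an unpublished treatment of some wild cases by Yun.

We begin by proving the upper bound in Conjecture~\ref{conj} with no hypotheses.
In both theorems below, $C$ is a constant
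depending only on $n$, $g$, $|\overline S|$, and~$d$.

\begin{theoremx}
For every $R$ and every $m\geq1$,
\[
N_m(R)\leq q^{md/2}\bigl(1+Cq^{-m/2}\bigr).
\]
\end{theoremx}

The proof is linear algebra on the Galois side.
The coefficients of the $L$-functions of $\sigma\otimes\sigma'^\vee$,
as $\sigma$ and $\sigma'$ run over the local systems being counted,
form a sequence of square matrices.
The functional equation shows that a combination of two of them,
taken near the middle of the sequence, is diagonal and invertible.
The Euler product bounds the ranks of both.
Rankin--Selberg orthogonality has been used before to bound the size of a family,
for instance in \cite{btz22}.
We reach the exponent $d/2$ because, once $R$ is fixed,
the matrix of root numbers has rank one.

A lower bound must contend with the possibility that $E(R)$ is empty.
There is one obvious obstruction.
Call $R$ \emph{admissible} if $(\det R_s)$ is the local monodromy
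of a Frobenius-fixed local system of rank one.
This is an explicit condition of class field theory,
and it holds if $N_m(R)\neq0$ for some~$m$ (Section~\ref{sec:llc:global}).

\begin{theoremx}
Let $R$ be admissible, and suppose that $g\geq2$ or that $d\geq n^3+n^2$.
Then for every $m\geq1$,
\[
\bigl|N_m(R)-q^{md/2}\bigr|\leq Cq^{m(d-1)/2}.
\]
\end{theoremx}

There is no restriction on the characteristic or on the wild ramification,
and no genericity hypothesis.
In particular, Conjecture~\ref{conj} holds for all curves of genus at least two.
We also obtain an existence theorem that uses no auxiliary point of ramification.

\begin{corollary}
Suppose that $g\geq2$ or that $d\geq n^3+n^2$.
Then $R$ is the local monodromy of a geometrically irreducible local system
on $X^\circ\otimes\F_{q^m}$ for some~$m$ if and only if $R$ is admissible.
In that case every $m$ with $q^m>C^2$ will do.
\end{corollary}

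We do not prove the lower bound in Conjecture~\ref{conj}
when $g\leq1$ and $d<n^3+n^2$,
apart from the cases in Remark~\ref{rem:generic}.
In that range admissibility does not suffice for existence,
as an unpunctured elliptic curve shows.

For the lower bound we construct a Poincar\'e series
and compute its norm exactly.
We show that almost all of the norm comes from cusp forms
with geometrically irreducible parameter,
and that no one of them accounts for more than
roughly the fraction $q^{-d/2}$ of its square.
So there must be many.
Their monodromy is either $R$ or a degeneration of~$R$,
and Theorem~A shows that the degenerations are too few to matter.

On the automorphic side, the exponent $d/2$ is suggested by Schwein's verification \cite{schwein24}
of the formal degree conjecture of Hiraga, Ichino, and Ikeda \cite{hii08}
for regular supercuspidals.
He measures the size of a representation by a sum of depths over roots
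and identifies this sum with half the conductor of the adjoint representation.
The sum is evaluated by folding a range of filtration jumps in half,
using a reflection symmetry.
His computation needs tame tori and odd residue characteristic,
so we cannot quote it.
Instead we use the functional equation
of the adjoint $L$-function, which is always available.
Applied globally, it gives Theorem~A.
Applied locally, it gives Theorem~\ref{thm:local},
which compares a sum of depths over roots with half the adjoint conductor
for an arbitrary inertial type.
The local functional equation was used in a related way
by Ichino, Lapid, and Mao \cite{ilm17} to compute formal degrees.

Section~\ref{sec:not} sets up notation
and Section~\ref{sec:llc} collects the facts we need
about the Langlands correspondence.
Section~\ref{sec:gal} proves the upper bound
and Section~\ref{sec:aut}, independently, the lower bound.
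Section~\ref{sec:com} puts them together.

\tableofcontents

\section{Notation}
\label{sec:not}

\subsection{Fields}
Let $F$ be the function field of~$X$, let $\A$ be its ring of adeles,
and let $\widehat\cO$ be the ring of integral adeles.
For a closed point~$x$, let $F_x$ be the completion,
$\cO_x$ its ring of integers, $\varpi_x$ a uniformizer, and $q_x=q^{\deg x}$.

\subsection{Estimates}
All implied constants depend only on $n$, $g$, $|\overline S|$, and~$d$.
These numbers do not change under extension of the constant field.
It therefore suffices to prove the theorems for $m=1$,
and we write $N(R)=N_1(R)$.

\subsection{Local systems}
Fix a prime $\ell\nmid q$ and an isomorphism $\Ql\simeq\mathbb C$.
Absolute values and weights refer to this isomorphism.
A \emph{local system} on $X^\circ$ is a lisse Weil $\Ql$-sheaf~$\sigma$,
and $\overline\sigma$ is its pullback to $\overline X{}^\circ$.
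A \emph{twist} of $\sigma$ is its tensor product
with a local system of rank one pulled back from~$\F_q$.
For $x\in X^\circ$, let $\sigma_x$ be the conjugacy class of geometric Frobenius.

An \emph{inertial type} at $x$ is an $\ell$-adic representation
of the inertia group~$I_x$ that extends to the Weil group.
By Grothendieck's monodromy theorem it amounts to
the restriction to $I_x$ of a Weil--Deligne representation,
together with the monodromy operator.
Its conductor is $\cond V=\dim V-\dim V^{I_x}+\Sw V$.
We regard $R$ as a family $(R_x)_{x\in S}$ of inertial types and set
\[
A=\sum_{x\in S}\deg x\cdot\cond\End R_x,
\qquad\text{so that}\qquad
d=(2g-2)n^2+2+A.
\]
A local system \emph{lies over} $R$ if for each $x\in S$
its monodromy at~$x$ has the same semisimplification as~$R_x$.

Let $\lambda=(\lambda_x)$ range over the families,
indexed by the closed points of~$X^\circ$,
of partitions with at most $n$ parts, almost all of them empty.
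Set $\deg\lambda=\sum|\lambda_x|\deg x$
and $s_\lambda(\sigma)=\prod s_{\lambda_x}(\sigma_x)$,
a product of Schur functions.
For $\sigma$ and $\sigma'$ of rank~$n$, Cauchy's identity reads
\begin{equation}
\label{eq:cauchy}
L(X^\circ,\sigma\otimes\sigma'^\vee,t)
=\sum_\lambda s_\lambda(\sigma)\,s_\lambda(\sigma'^\vee)\,t^{\deg\lambda}.
\end{equation}

\subsection{Groups}
Let $G=\GL_n$, let $U$ be the group of upper unitriangular matrices,
and let $K=G(\widehat\cO)$.
Let $e_n$ be the row vector $(0,\dots,0,1)$.
An additive character~$\psi$ defines a character
$\psi_U(u)=\psi(\sum u_{j,j+1})$ of~$U$.
Normalize Haar measures so that $K$ and $U(F)\backslash U(\A)$ have volume one,
give discrete groups the counting measure, and use quotient measures on quotients.

For $h\in G(\A)$, let $E_h$ be the vector bundle on~$X$
with generic fiber $F^n$ and completed stalks $h_x\cO_x^n$.
If $h\in U(\A)bK$ with $b=\diag(b_1,\dots,b_n)$,
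then the standard flag of~$F^n$ gives a flag of subbundles of~$E_h$
whose $j$th graded piece is $\cO_X(-\operatorname{div}b_j)$.

\section{Langlands correspondence}
\label{sec:llc}
This section recalls the results that let us pass
between local systems and automorphic forms.
We need the global correspondence,
a supply of representations of $G(\cO_x)$ that detect inertial types,
and two consequences of the Riemann hypothesis.

\subsection{Cusp forms}
\label{sec:llc:global}
Lafforgue \cite[VI.9, VI.10, VII.5, VII.6]{lafforgue02}
constructed a bijection $\pi\mapsto\sigma_\pi$
from the unitary cuspidal representations of $G(\A)$ unramified outside~$S$
to the irreducible local systems of rank~$n$ on~$X^\circ$ that are pure of weight zero.
Every $\pi_x$ is tempered, and the bijection is compatible at every place
with the local correspondence of Laumon, Rapoport, and Stuhler \cite{lrs93}.
Moreover, every irreducible local system has a twist that is pure of weight zero.

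A Frobenius-fixed element of $E(R)$ descends to $X^\circ$, uniquely up to twist.
So $N(R)$ is the number of twist classes of $\pi$
for which $\overline\sigma_\pi$ is irreducible with monodromy~$R$.

Let $\omega_x$ be the character of $\cO_x^\times$ attached to $\det R_x$.
By class field theory, $R$ is admissible if and only if
$\prod_{x\in S}\omega_x$ is trivial on~$\F_q^\times$.
Extending the constant field composes this character with the norm,
which is surjective.
Hence admissibility is insensitive to the constant field,
and it holds if some $N_m(R)$ is nonzero.

\subsection{Types}
The inertial type of an irreducible representation of $G(F_x)$
is by definition that of its Langlands parameter.

\begin{lemma}[{\cite[Section~6, Proposition~2]{schneider_zink99}}]
\label{lem:types}
For each inertial type $R_x$ of dimension~$n$
there is an irreducible smooth representation $\tau_x$ of $G(\cO_x)$
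with the following properties.
\begin{enumerate}
\item
Some irreducible tempered representation of type $R_x$ contains~$\tau_x$.
\item
If an irreducible smooth representation of type $R'_x$ contains~$\tau_x$,
then $R'_x$ and $R_x$ have the same semisimplification.
\item
If that representation is tempered, then either $R'_x=R_x$
or $\cond\End R'_x<\cond\End R_x$.
\end{enumerate}
\end{lemma}

Here is the translation from the language of Schneider and Zink.
Their $\tau_x$ is a constituent of the representation of $G(\cO_x)$
induced from the Bushnell--Kutzko type \cite{bushnell_kutzko99}
of a Bernstein component, which gives~(2).
They show that it occurs in the tempered representations of type~$R_x$,
and that it occurs in a tempered representation of type~$R'_x$
only if, on each isotypic component,
the Jordan type of the monodromy operator of~$R'_x$ is dominated by that of~$R_x$.
Moving strictly down in the dominance order enlarges the centralizer
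and leaves the Swan conductor unchanged, which gives~(3).

\subsection{Weights}
Let $\sigma$ be a semisimple local system that lies over~$R$
and is pure of weight zero.
Then $\overline\sigma$ is semisimple.
Let $\Theta=\Theta_\sigma$ be the action of Frobenius
on the algebra $\End(\overline\sigma)$ of global endomorphisms.
Its eigenvalues have absolute value one.
They are closed under inversion, because $\Theta$ preserves the trace form,
so $\tr\Theta^{-j}=\tr\Theta^j$ is real.
For $x\in X^\circ$ set
\[
\chi_x(\sigma)=|\tr\sigma_x|^2-1.
\]
This is the character of the adjoint representation,
of highest weight $(1,0,\dots,0,-1)$, and it is bounded by~$n^2$.

\begin{lemma}
\label{lem:weights}
Let $\sigma$ be as above.
\begin{enumerate}
\item
For $1\leq j\leq2n$,
\[
\tr\Theta^j-1=\frac j{q^j}\sum_{x\in X^\circ,\ \deg x=j}\chi_x(\sigma)+O(q^{-1/2}).
\]
\item
Let $b_k=\sum_{\deg\lambda=k}|s_\lambda(\sigma)|^2$.
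If $\overline\sigma$ is irreducible then $q^{-k}b_k$ converges
to a positive number~$\rho$ with $\rho^{-1}=1+O(q^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Frobenius acts on $H^2_c(\overline X{}^\circ,\sigma\otimes\sigma^\vee)$ as $q\Theta$.
The Swan conductors of $\sigma\otimes\sigma^\vee$ are those of $\End R_x$.
So the other cohomology groups have dimension $O(1)$,
by the Grothendieck--Ogg--Shafarevich formula,
and their eigenvalues have absolute value at most $q^{1/2}$
\cite[3.3]{deligne80}.
The trace formula gives
\[
\sum_{y\in X^\circ(\F_{q^j})}\tr(\Frob_y\mid\sigma\otimes\sigma^\vee)
=q^j\tr\Theta^j+O(q^{j/2}).
\]
There are $q^j+O(q^{j/2})$ terms, and $O(q^{j/2})$ of them
come from points of degree less than~$j$.
This proves~(1).

For (2), equation \eqref{eq:cauchy} gives
$\sum b_kt^k=L(X^\circ,\sigma\otimes\sigma^\vee,t)=H(t)/(1-qt)$,
where $H$ is a product of $O(1)$ factors $(1-\alpha t)^{\pm1}$
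with $|\alpha|\leq q^{1/2}$.
So $q^{-k}b_k$ converges to $\rho=H(q^{-1})$.
\end{proof}

\section{Galois side}
\label{sec:gal}
In this section we prove Theorem~A.
We may assume that $N(R)\neq0$.
Let $\sigma_1,\dots,\sigma_N$ be local systems, pure of weight zero,
that represent distinct Frobenius-fixed elements of~$E(R)$.
We first build an invertible $N\times N$ matrix from their $L$-functions
and then bound its rank.

\subsection{Functional equation}
Let $\mathcal F_{ij}$ be the direct image
of $\sigma_i\otimes\sigma_j^\vee$ under $X^\circ\to X$, and write
\[
L_{ij}(t)=L(X,\mathcal F_{ij},t)=\sum_k c_k(i,j)\,t^k,
\]
with $c_k(i,j)=0$ for $k<0$.
The local monodromy of $\sigma_i\otimes\sigma_j^\vee$ is $\End R_x$ for all $i$ and~$j$,
so every $\mathcal F_{ij}$ has Euler characteristic $2-d$.
If $i\neq j$ then $H^0$ and $H^2$ vanish, and $L_{ij}$ is a polynomial.
If $i=j$ then
\[
L_{ii}(t)=\frac{Q_i(t)}{(1-t)(1-qt)},
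\]
where $Q_i$ has degree~$d$ and reciprocal roots of absolute value $q^{1/2}$
\cite[3.2.3]{deligne80}.
The cup product and the trace form give a perfect alternating pairing
on $H^1(\overline X,\mathcal F_{ii})$, so $d=2e$ for an integer $e\geq0$.
Duality gives constants $\varepsilon_{ij}$ such that
\begin{equation}
\label{eq:fe}
L_{ij}(t)=\varepsilon_{ij}\,t^{2e-2}L_{ji}\bigl(1/(qt)\bigr).
\end{equation}

\begin{lemma}
\label{lem:diagonal}
The matrix with entries
$B_{ij}=c_e(i,j)-q^{2-e}\varepsilon_{ij}\,c_{e-2}(j,i)$
is diagonal and invertible.
\end{lemma}

\begin{proof}
By \eqref{eq:fe}, $B_{ij}$ is the coefficient of $t^e$
in the Laurent expansion of $L_{ij}$ at~$0$,
minus the same coefficient in the expansion at~$\infty$.
This difference vanishes for a polynomial.
It equals $1$ for $(1-t)^{-1}$ and $q^e$ for $(1-qt)^{-1}$.
Hence $B_{ij}=0$ for $i\neq j$, and partial fractions give
\[
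B_{ii}=\frac{q^{e+1}Q_i(q^{-1})-Q_i(1)}{q-1}.
\]
If $|\alpha|=q^{1/2}$ then $|1-\alpha|=q^{1/2}|1-\alpha/q|\neq0$.
So $|Q_i(1)|=q^e|Q_i(q^{-1})|\neq0$, and $B_{ii}\neq0$.
\end{proof}

\subsection{Local factors}
We now examine how the local factors depend on $i$ and~$j$.

\begin{lemma}
\label{lem:rank}
With the notation above, the following hold.
\begin{enumerate}
\item
There are scalars $u_i$ and $v_j$ such that $\varepsilon_{ij}=u_iv_j$.
\item
For $0\leq k\leq e$, the matrix $(c_k(i,j))$ has rank at most $q^k+O(q^{k-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be any closed point of~$X$.
The local factors at $x$ depend only on
Frobenius-semisimplified Weil--Deligne representations.
Each of these is a sum of indecomposables,
and an indecomposable is the tensor product
of an irreducible representation of the Weil group with a special representation.
The restriction of that irreducible representation to inertia
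is the sum over one Frobenius orbit of irreducibles,
and it determines the representation up to unramified twist.
So the inertial type determines the indecomposable summands up to unramified twist.
Thus there are representations $V_{x,r}$, independent of~$i$,
such that the representation of $\sigma_i$ at~$x$ is
\[
\bigoplus_r V_{x,r}\otimes\eta(\zeta_{i,x,r}),
\]
where $\eta(\zeta)$ is the unramified character with value $\zeta$ on Frobenius.
The representation of $\sigma_i\otimes\sigma_j^\vee$ at~$x$ is then
\begin{equation}
\label{eq:adjoint}
\bigoplus_{r,r'}V_{x,r}\otimes V_{x,r'}^\vee
\otimes\eta\bigl(\zeta_{i,x,r}/\zeta_{j,x,r'}\bigr).
\end{equation}

By Laumon's product formula \cite[3.2.1.1]{laumon87},
$\varepsilon_{ij}$ is a fixed power of~$q$ times a product of local constants.
These equal~$1$ outside a finite set of places independent of $i$ and~$j$.
Twisting a Weil--Deligne representation by $\eta(\zeta)$
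multiplies its local constant by a power of~$\zeta$,
with an exponent depending only on its conductor, its dimension,
and the additive character \cite[Sections~3.4 and~4.1]{tate79}.
By \eqref{eq:adjoint}, $\varepsilon_{ij}$ is therefore a constant
times a fixed monomial in the ratios $\zeta_{i,x,r}/\zeta_{j,x,r'}$.
This proves~(1).

For (2), let $p_k$ be the number of families $\lambda$ of degree~$k$.
By \eqref{eq:cauchy}, the coefficient of $t^k$
in $L(X^\circ,\sigma_i\otimes\sigma_j^\vee,t)$
defines a matrix of rank at most~$p_k$.
The generating function of the $p_k$ is $\prod_{r=1}^nZ(X^\circ,t^r)$,
so $p_k\leq q^k+O(q^{k-1/2})$ by Weil's theorem.
By \eqref{eq:adjoint}, the coefficient of $t^l$
in the product of the Euler factors at~$S$
is a fixed polynomial of degree at most~$l$ in $O(1)$ of the ratios above.
Each monomial defines a matrix of rank one,
so for $l\leq e$ this coefficient defines a matrix of rank $O(1)$.
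For $l=0$ it is identically~$1$.
The rank of an entrywise product is at most the product of the ranks.
Hence the rank of $(c_k(i,j))$ is at most
$p_k+O(p_{k-1}+\dots+p_0)$.
\end{proof}

\subsection{Upper bound}
The theorem follows at once.

\setcounter{theoremx}{0}
\begin{theoremx}
For every $R$, we have $N(R)\leq q^{d/2}\bigl(1+O(q^{-1/2})\bigr)$.
\end{theoremx}

\begin{proof}
By Lemma~\ref{lem:diagonal}, the matrix $B$ has rank~$N$.
By Lemma~\ref{lem:rank}(1), its second term is obtained
from the transpose of $(c_{e-2}(i,j))$ by scaling rows and columns.
So Lemma~\ref{lem:rank}(2) gives
\[
N\leq\rank(c_e(i,j))+\rank(c_{e-2}(i,j))\leq q^e+O(q^{e-1/2}).
\qedhere
\]
\end{proof}

\section{Automorphic side}
\label{sec:aut}
In this section we produce many cusp forms containing the types of Lemma~\ref{lem:types}.
Section~\ref{sec:aut:local} finds a vector in each type
on which the unipotent group acts by a sufficiently deep character.
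Section~\ref{sec:aut:poincare} builds a Poincar\'e series from these vectors.
The depth has two effects.
It makes the Kloosterman terms vanish,
which lets us discard the reducible parameters in Section~\ref{sec:aut:red}.
It also makes the contribution of each cusp form small,
as we show in Section~\ref{sec:aut:cusp}.

\subsection{Depths and the adjoint conductor}
\label{sec:aut:local}
Fix a place~$x$ and a character $\psi^\circ$ of~$F_x$
that is trivial on $\cO_x$ but not on $\varpi_x^{-1}\cO_x$.
For $c=(c_1,\dots,c_{n-1})\in\Z^{n-1}$,
let $a_c=\diag(a_1,\dots,a_n)$ be given by $a_n=1$ and $a_{j+1}/a_j=\varpi_x^{c_j}$.
Define a character of $U(\cO_x)$ by
\[
\psi_c(u)=\psi^\circ_U(a_cua_c^{-1})
=\psi^\circ\Bigl(\sum_j\varpi_x^{-c_j}u_{j,j+1}\Bigr),
\]
and set $|c|=\sum_j jc_j=-\ord\det a_c$.
If we assign depth $c_j$ to the $j$th simple root and extend additively,
then $|c|$ is the sum of the depths of the roots in the last column.

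\begin{theorem}
\label{thm:local}
The representation $\tau_x$ of Lemma~\ref{lem:types} can be chosen
to occur in $\Ind_{U(\cO_x)}^{G(\cO_x)}\psi_c$
for some $c$ with nonnegative entries such that
\[
|c|\geq\tfrac12\cond\End R_x.
\]
\end{theorem}

\begin{proof}
Start with any $\tau=\tau_x$ as in Lemma~\ref{lem:types},
and let $\pi$ be a tempered representation of type $R_x$ containing it.
Then $\pi$ is generic.
Choose a nonzero $\tau$-isotypic function $W$
in its Whittaker model with respect to~$\psi^\circ_U$.
Let $w_0$ be the antidiagonal permutation matrix and set
\[
W^\sharp(h)=\overline{W(w_0\,{}^th^{-1})},
\qquad
\tau^\sharp(k)=\overline{\tau({}^tk^{-1})}.
\]
Then $W^\sharp$ is $\tau^\sharp$-isotypic
and transforms on the left by~$\psi^\circ_U$.
By the theorem of Gelfand and Kazhdan \cite{gelfand_kazhdan75},
transpose-inverse carries each irreducible smooth representation to its contragredient.
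So $\tau$ and $\tau^\sharp$ occur in the same irreducible representations,
and $\tau^\sharp$ also satisfies Lemma~\ref{lem:types}.

Let $\Phi$ be the indicator function of $\cO_x^n$, put $y=q_x^{-s}$,
and consider the Rankin--Selberg integral
\[
Z(y,W)=\int_{U(F_x)\backslash G(F_x)}|W(h)|^2\,\Phi(e_nh)\,y^{\ord\det h}\,dh.
\]
Let $\kappa(W)$ be the largest value of $|c|$
for which $W$ does not vanish identically on $a_cG(\cO_x)$.
It is finite because $W$ is smooth.
The integrand has no cancellation, and $|W|$ is invariant under the center.
So the lowest exponent of the Laurent series $Z(y,W)$ is exactly $-\kappa(W)$.

By \cite[Theorem~2.7]{jpss83}, the quotient
$Q(y)=Z(y,W)/L(s,\pi\times\pi^\vee)$ is a Laurent polynomial.
Its lowest exponent is again $-\kappa(W)$.
Define $Q^\sharp$ from $W^\sharp$ in the same way.
Since $\Phi$ is its own Fourier transform,
the local functional equation in the same theorem says that
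\[
Q^\sharp\bigl(1/(q_xy)\bigr)=\epsilon\,y^{\cond\End R_x}\,Q(y)
\]
for a constant $\epsilon\neq0$.
Here we have used that the local correspondence preserves $\varepsilon$-factors of pairs.
The highest exponent on the left is $\kappa(W^\sharp)$
and the lowest on the right is $\cond\End R_x-\kappa(W)$.
Therefore
\[
\kappa(W)+\kappa(W^\sharp)\geq\cond\End R_x.
\]

After interchanging $(\tau,W)$ with $(\tau^\sharp,W^\sharp)$ if necessary,
we find $c$ with $|c|\geq\frac12\cond\End R_x$
such that $k\mapsto W(a_ck)$ is a nonzero $\tau$-isotypic vector in $\Ind\psi_c$.
Replacing the negative entries of $c$ by zero
does not change $\psi_c$ and does not decrease~$|c|$.
\end{proof}

\subsection{Poincar\'e series}
\label{sec:aut:poincare}
For the rest of the section, assume the hypotheses of Theorem~B.

Fix a nontrivial character $\psi$ of $\A/F$.
Write $\psi_x(y)=\psi_x^\circ(\varpi_x^{o_x}y)$ with $\psi_x^\circ$ as above,
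so that $\sum o_x\deg x=2g-2$.
For $x\in S$, choose $\tau_x$ and $c_x$ by Theorem~\ref{thm:local},
and a nonzero $\tau_x$-isotypic function $\phi_x\in\Ind\psi_{c_x}$.
For $x\notin S$, take $\tau_x$ trivial, $c_x=0$, and $\phi_x=1$.
Put $\tau=\bigotimes\tau_x$ and $\phi=\prod\phi_x$.
Let $a\in G(\A)$ be the diagonal matrix
whose component at $x$ is $a_{c_x+(o_x,\dots,o_x)}$.
Then the formula
\[
W(uak)=\psi_U(u)\phi(k)\qquad(u\in U(\A),\ k\in K)
\]
defines a function on $U(\A)aK$, which we extend by zero to $G(\A)$.
Let $\|W\|$ be its norm on $U(\A)\backslash G(\A)$.
Since $W$ has compact support modulo $U(F)$, the Poincar\'e series
\[
P(h)=\sum_{\gamma\in U(F)\backslash G(F)}W(\gamma h)
\]
is a compactly supported, $\tau$-isotypic function on $G(F)\backslash G(\A)$.

Let $L_1,\dots,L_n$ be the graded pieces of the flag of~$E_a$,
and put $C_j=\sum_xc_{x,j}\deg x$.
Then $L_n=\cO_X$ and
\begin{equation}
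\label{eq:degrees}
\deg L_j-\deg L_{j+1}=2g-2+C_j,
\qquad C_j\geq0,
\qquad \sum_jjC_j\geq\tfrac12A.
\end{equation}
For $0<i<n$, consider the line bundle
\[
M_i=(L_1\otimes\dots\otimes L_i)\otimes(L_{n-i+1}\otimes\dots\otimes L_n)^{-1}.
\]
Its degree is $\sum_j\min(i,j,n-i,n-j)(2g-2+C_j)$.
These weights sum to $i(n-i)$, and each is at least $j/(n-1)$.
Hence
\begin{equation}
\label{eq:M}
\deg M_i\geq i(n-i)(2g-2)+\frac A{2(n-1)}.
\end{equation}

\begin{lemma}
\label{lem:divisors}
Each $M_i$ has positive degree.
For $1\leq k\leq2n-1$, there are $O(q^{k-1})$ effective divisors $D$ of degree~$k$
such that $H^0(X,M_i^{-1}(D))\neq0$ for some~$i$.
\end{lemma}

\begin{proof}
Suppose first that $g\leq1$, so that $d\geq n^3+n^2$.
If $g=0$ then $A\geq n^3+3n^2-2\geq n(n-1)(n+4)$,
while $2i(n-i)\leq n^2/2$.
If $g=1$ then $A\geq n^3+n^2-2\geq4n(n-1)$.
In both cases \eqref{eq:M} gives $\deg M_i\geq2n$, and there are no such divisors.

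If $g\geq2$ then $\deg M_i\geq(n-1)(2g-2)\geq2n-2$.
A divisor $D$ as in the statement lies in the linear system $|M_i(D')|$
for an effective $D'$ of degree $k-\deg M_i\leq1$.
If $D'=0$, this system has dimension at most $k-1$.
If $\deg D'=1$ then necessarily $g=2$ and $k=2n-1\geq3$.
There are then $O(q)$ choices of~$D'$,
and each system has dimension $k-2$ by Riemann--Roch.
\end{proof}

For $x\in X^\circ$, let $T_x$ be the spherical Hecke operator
given by the character of the adjoint representation under the Satake isomorphism.
For a reduced effective divisor $D$ on $X^\circ$, let $T_D=\prod_{x\in D}T_x$,
with $T_0$ the identity.
The next lemma is a case of the Petersson--Kuznetsov formula
in which there are no Kloosterman sums.

\begin{lemma}
\label{lem:petersson}
Suppose that $H^0(X,M_i^{-1}(D))=0$ for $0<i<n$. Then
\[
\langle T_DP,P\rangle=
\begin{cases}
(q-1)\|W\|^2&\text{if }D=0,\\
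0&\text{otherwise.}
\end{cases}
\]
In particular, $\|P\|^2=(q-1)\|W\|^2$.
\end{lemma}

\begin{proof}
The function $T_DP$ is the Poincar\'e series of $W'=T_DW$.
By Shintani's formula \cite{shintani76}, in the dual form used in \cite{fgkv98},
$W'$ is supported on $U(\A)a'K$, where
\[
a'=a\cdot\prod_{x\in D}\diag(\varpi_x,1,\dots,1,\varpi_x^{-1}).
\]
The graded pieces of $E_{a'}$ are $L_1(-D),L_2,\dots,L_{n-1},L_n(D)$.
Unfolding gives
\[
\langle T_DP,P\rangle
=\sum_{\gamma\in U(F)\backslash G(F)/U(F)}
\int_{U_\gamma(F)\backslash G(\A)}W'(\gamma h)\overline{W(h)}\,dh,
\qquad U_\gamma=U\cap\gamma^{-1}U\gamma.
\]
Take $\gamma=wb$ with $w$ a permutation matrix and $b$ diagonal,
and suppose that the corresponding term is nonzero.
Integrating over $U_\gamma(F)\backslash U_\gamma(\A)$ shows that
\begin{equation}
\label{eq:relevant}
\psi_U(\gamma u\gamma^{-1})=\psi_U(u)\quad\text{for all }u\in U_\gamma(\A).
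\end{equation}

If $w(j)<w(j+1)$ then $U_\gamma$ contains the $j$th simple root group,
and \eqref{eq:relevant} forces $w(j+1)=w(j)+1$.
So the sequence $w(1),\dots,w(n)$ consists of runs of consecutive integers,
each lying below the one before.
Suppose that $w\neq1$, and let $i<n$ be the length of the first run.
Then $\gamma$ carries the span of the first $i$ basis vectors
onto the span of the last~$i$.
Choose $h\in U(\A)aK$ with $\gamma h\in U(\A)a'K$.
The isomorphism $\gamma:E_h\to E_{\gamma h}$ induces a generically invertible map
from the rank-$i$ member of the flag of~$E_h$
to the rank-$i$ quotient in the flag of~$E_{\gamma h}$.
Its determinant is a nonzero section of $M_i^{-1}(D)$, contrary to hypothesis.

So $w=1$, and \eqref{eq:relevant} shows that $\gamma$ is a scalar $z\in F^\times$.
Comparing the first and last entries of $za$ and $a'$
gives $\operatorname{div}z=D=-D$.
Hence $D=0$ and $z\in\F_q^\times$.
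The central character of $\tau_x$ is $\omega_x$ by Lemma~\ref{lem:types}(1).
Since $R$ is admissible, $W(zh)=W(h)$, and each $z$ contributes $\|W\|^2$.
The last assertion follows because $\deg M_i>0$.
\end{proof}

\subsection{Reducible parameters}
\label{sec:aut:red}
We now expand $P$ spectrally.
The space $L^2(G(F)\backslash G(\A))$ is a direct integral of representations
induced from the discrete spectra of Levi subgroups \cite{mw95}.
The discrete spectrum of a general linear group
consists of cuspidal representations and of Speh representations \cite{mw89}.
The pairing of $P$ with an Eisenstein series
unfolds to the pairing of $W$ with its Whittaker coefficient.
Noncuspidal Speh representations are not generic,
and neither is anything induced from them.
So only representations induced from unitary cuspidal
$\pi_1\otimes\dots\otimes\pi_r$ contribute to~$P$.
Those that contribute contain~$\tau$.
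Thus their parameters $\sigma=\bigoplus\sigma_{\pi_i}$
are semisimple local systems on $X^\circ$, pure of weight zero,
and they lie over~$R$ by Lemma~\ref{lem:types}(2).

We obtain a probability measure $\mu$ on the set of such $\sigma$,
the spectral measure of $P/\|P\|$, for which
\begin{equation}
\label{eq:moments}
\int\prod_{x\in D}\chi_x(\sigma)\,d\mu(\sigma)=\frac{\langle T_DP,P\rangle}{\|P\|^2}.
\end{equation}
For $\pi$ cuspidal, let $P_\pi$ be the orthogonal projection of~$P$
to the part of the spectrum belonging to the twists of~$\pi$.
The twist class of $\sigma_\pi$ then has measure $\|P_\pi\|^2/\|P\|^2$.

To detect reducibility we use the Fej\'er kernel. Define
\[
\Delta(\sigma)=\sum_{0<|j|<2n}\Bigl(1-\frac{|j|}{2n}\Bigr)\bigl(\tr\Theta_\sigma^j-1\bigr)
+n\bigl(\tr\Theta_\sigma-1\bigr)^2.
\]

\begin{lemma}
\label{lem:fejer}
If $\overline\sigma$ is irreducible then $\Delta(\sigma)=0$.
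Otherwise $\Delta(\sigma)\geq1$.
\end{lemma}

\begin{proof}
The first statement is clear.
Let $r$ be the number of irreducible summands of~$\sigma$.
By Clifford theory, each summand becomes over $\overline X{}^\circ$
a sum of distinct irreducibles, permuted cyclically by Frobenius.
So the multiplicities in $\overline\sigma$ are at most~$r$,
and $\dim\End(\overline\sigma)\leq nr$.
The eigenvalue $1$ of $\Theta$ has multiplicity at least~$r$.
The function $\sum_{|j|<2n}(1-|j|/2n)z^j$ is nonnegative on the unit circle
and equals $2n$ at $z=1$.
Summing it over the eigenvalues of~$\Theta$ and removing the term $j=0$,
we find that the sum over~$j$ in $\Delta(\sigma)$ is at least
\[
2nr-nr-(2n-1)=n(r-2)+1.
\]
This settles the case $r\geq2$.
If $r=1$ and $\overline\sigma$ is reducible,
then $\Theta$ permutes a basis of idempotents without fixed points.
So $\tr\Theta=0$ and $\Delta(\sigma)\geq(1-n)+n$.
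\end{proof}

\begin{corollary}
\label{cor:reducible}
The set of $\sigma$ for which $\overline\sigma$ is reducible
has $\mu$-measure $O(q^{-1/2})$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:fejer}, it suffices to bound the integral of~$\Delta$.
Let $1\leq j\leq2n-1$.
By \eqref{eq:moments} and Lemmas~\ref{lem:divisors} and~\ref{lem:petersson},
the integral of $\chi_x$ vanishes for all but $O(q^{j-1})$ closed points $x$ of degree~$j$.
It is $O(1)$ for the others.
So Lemma~\ref{lem:weights}(1) shows that
$\tr\Theta^j-1$ has integral $O(q^{-1/2})$.
The same lemma gives
\[
(\tr\Theta-1)^2=q^{-2}\sum_{x\neq y}\chi_x(\sigma)\chi_y(\sigma)+O(q^{-1/2}),
\]
the sum being over pairs of rational points of~$X^\circ$.
Taking $D=x+y$, we see that all but $O(q)$ of the terms integrate to zero.
\end{proof}

\subsection{Cusp forms}
\label{sec:aut:cusp}
It remains to bound the contribution of a single twist class.

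\begin{lemma}
\label{lem:atom}
Let $\pi$ be a unitary cuspidal representation, unramified outside~$S$,
with $\overline\sigma_\pi$ irreducible. Then
\[
\|P_\pi\|^2\leq q^{-d/2}\bigl(1+O(q^{-1/2})\bigr)\|P\|^2.
\]
\end{lemma}

\begin{proof}
We may assume that $P_\pi\neq0$, so that $\sigma=\sigma_\pi$ lies over~$R$.
Let $G(\A)^\nu$ be the set of $h$ with $\deg E_h=\nu$, and let $\nu_0=\deg E_a$.
The part of the spectrum belonging to the twists of~$\pi$
is the closed span of the restrictions of the forms in~$\pi$ to the sets $G(\A)^\nu$.
Since $P$ is $\tau$-isotypic and supported on $G(\A)^{\nu_0}$,
its projection $P_\pi$ is the restriction to $G(\A)^{\nu_0}$
of a $\tau$-isotypic form $f\in\pi$.

Let $W_f$ be the $\psi_U$-Whittaker coefficient of~$f$.
For diagonal $b$, let $I(b)$ be the integral of $|W_f|^2$
over $U(\A)\backslash U(\A)bK$.
Unfolding and the Cauchy--Schwarz inequality give
\begin{equation}
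\label{eq:cs}
\|P_\pi\|^2=\langle f,P\rangle
=\int_{U(\A)\backslash G(\A)}W_f\overline W
\leq I(a)^{1/2}\,\|W\|.
\end{equation}

To bound $I(a)$, let $\Phi$ be the indicator function of $\widehat\cO^n$.
The row vectors $\xi\in F^n$ with $\Phi(\xi h)=1$ are the sections of $E_h^\vee$.
So the Rankin--Selberg unfolding \cite[Section~4]{jacquet_shalika81},
taken one degree at a time, is the identity
\begin{equation}
\label{eq:rs}
\int_{U(\A)\backslash G(\A)^\nu}|W_f(h)|^2\,\Phi(e_nh)\,dh
=\int_{G(F)\backslash G(\A)^\nu}|f(h)|^2\bigl(|H^0(X,E_h^\vee)|-1\bigr)\,dh.
\end{equation}
Take $\nu=\nu_0-k$ with $k$ a large multiple of~$n$.

On the left of \eqref{eq:rs}, keep only the sets $U(\A)a\varpi^\lambda K$
with $\deg\lambda=k$, where
$\varpi^\lambda=\prod_x\diag(\varpi_x^{\lambda_{x,1}},\dots,\varpi_x^{\lambda_{x,n}})$.
On these sets $\Phi(e_nh)=1$, because the last entry of $a$ is~$1$.
The form $f$ is spherical outside~$S$, so Shintani's formula gives
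$I(a\varpi^\lambda)=|s_\lambda(\sigma)|^2I(a)$.
Here the modulus character in that formula cancels the change in volume.
Thus the left side is at least $b_kI(a)$,
in the notation of Lemma~\ref{lem:weights}.

On the right, use that $|f|$ is invariant under the center
and that $X$ has a line bundle of degree one.
The integral of $|f|^2$ in degree~$\nu$ is therefore $\|P_\pi\|^2$.
A cusp form is supported on finitely many bundles of degree~$\nu_0$,
and the bundles in the support in degree~$\nu$ are their twists
by a line bundle of degree $-k/n$.
For $k$ large, these satisfy $H^1(X,E_h^\vee)=0$.
So the right side is at most $q^{n(1-g)-\nu_0+k}\|P_\pi\|^2$.

Let $k$ tend to infinity. By Lemma~\ref{lem:weights}(2),
\[
I(a)\leq\rho^{-1}q^{n(1-g)-\nu_0}\|P_\pi\|^2.
\]
By \eqref{eq:degrees},
\[
n(g-1)+\nu_0=n(g-1)+\sum_jj(2g-2+C_j)\geq(g-1)n^2+\tfrac12A=\tfrac12d-1.
\]
Combining this with \eqref{eq:cs} gives
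$\|P_\pi\|^2\leq\rho^{-1}q^{1-d/2}\|W\|^2$.
Finally, $\|P\|^2=(q-1)\|W\|^2$ by Lemma~\ref{lem:petersson}.
\end{proof}

\subsection{Summary}
By Corollary~\ref{cor:reducible}, the geometrically irreducible parameters
have total measure $1-O(q^{-1/2})$.
By Lemma~\ref{lem:atom}, each of their twist classes
has measure at most $q^{-d/2}(1+O(q^{-1/2}))$.
We have proved the following.

\begin{theorem}
\label{thm:lower}
Under the hypotheses of Theorem~B, there are at least
\[
q^{d/2}\bigl(1-O(q^{-1/2})\bigr)
\]
twist classes of unitary cuspidal representations $\pi$
that contain $\tau$ and for which $\overline\sigma_\pi$ is irreducible.
\end{theorem}

\section{Comparison}
\label{sec:com}
Theorem~\ref{thm:lower} counts some local systems whose monodromy is not~$R$.
We remove them using the upper bound.

\setcounter{theoremx}{1}
\begin{theoremx}
Let $R$ be admissible, and suppose that $g\geq2$ or that $d\geq n^3+n^2$.
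Then $N(R)=q^{d/2}+O(q^{(d-1)/2})$.
\end{theoremx}

\begin{proof}
Let $\pi$ be one of the representations in Theorem~\ref{thm:lower},
and let $R'$ be the local monodromy of $\sigma_\pi$.
The components of~$\pi$ are tempered.
By Lemma~\ref{lem:types}, $R'$ has the same semisimplification as~$R$,
and either $R'=R$ or $d(R')\leq d-1$.
Such an $R'$ is determined by the Jordan types of its monodromy operators,
so there are $O(1)$ possibilities.
Theorem~A gives $N(R')=O(q^{(d-1)/2})$ for each $R'\neq R$.
Hence Theorem~\ref{thm:lower} implies that
$N(R)\geq q^{d/2}-O(q^{(d-1)/2})$.
The opposite inequality is Theorem~A for $R$ itself.
\end{proof}

\begin{remark}
\label{rem:generic}
Suppose that $R$ is admissible and that every local system lying over~$R$
is geometrically irreducible, as happens when some $R_s$ is irreducible.
Then Corollary~\ref{cor:reducible} is automatic,
and the rest of the proof uses only that the $M_i$ have positive degree.
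By \eqref{eq:M}, the conclusion of Theorem~B therefore also holds for such~$R$
when $g=1$ and $A>0$, and when $g=0$ and $A>n^2(n-1)$.
\end{remark}

\end{document}
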